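\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The many Patterson--Sullivan measures]{The many Patterson--Sullivan measures of a degenerate Kleinian surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan proved that a singly degenerate Kleinian surface group of bounded geometry has a unique Patterson--Sullivan measure. We show that uniqueness fails in unbounded geometry. In every genus $g\ge 3$, the boundary of each Bers slice contains a dense set of groups without parabolics whose limit sets carry at least $2g-4$ mutually singular ergodic Patterson--Sullivan measures.
\end{abstract}

\maketitle

\section*{}
\setcounter{section}{1}

Let $S$ be a closed oriented surface of genus $g\ge 2$, and let $\Gamma\cong\pi_1(S)$ be a Kleinian group without parabolics. Its limit set carries a Patterson--Sullivan measure \cite{Pat,Su84}. This measure is unique if $\Gamma$ is quasifuchsian \cite{Su84}. It is also unique if $\Gamma$ is doubly degenerate, when it is Lebesgue measure (see \cite{CuSh}).

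The remaining groups are singly degenerate. For them the Patterson--Sullivan measures correspond to the positive harmonic functions on $N={\bf H}^3/\Gamma$ which vanish at the conformal boundary. In 1981 Sullivan \cite{Su81} proved uniqueness when the degenerate end has bounded geometry. Bishop and Jones \cite{BJlil}, also assuming bounded geometry, identified the measure with a Hausdorff measure. Anderson, Falk and Tukia \cite{AFT} associated conformal measures to ends in much greater generality. As far as we know, it has remained open whether a degenerate end can carry more than one such measure. We show that it can carry many.

\begin{thm}\label{main}
Let $g\ge3$. The boundary of every Bers slice of $S$ contains a dense set of singly degenerate groups without parabolics, each of which has at least $2g-4$ mutually singular ergodic Patterson--Sullivan measures.
\end{thm}

In particular, a Patterson--Sullivan measure of a singly degenerate group need not be ergodic.

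The idea comes from the work of Canary and Storm \cite{CS} on unmarked Kleinian surface groups. They show that any sequence of surface groups has a subsequence which converges after re-marking, provided that the surface is allowed to \emph{shatter} along a multicurve. Apply this to cross-sections exiting a degenerate end. In bounded geometry nothing shatters. Harnack's inequality then holds uniformly on each cross-section, and this gives uniqueness. In general it holds only on each of the pieces, of which there are at most $2g-2$. One may therefore hope to give different pieces different harmonic functions.

The obstacle is that every curve of the multicurve must eventually be replaced, and its two sides are joined when this happens. We reserve two pairs of pants to serve as a moving buffer, and give the other $2g-4$ different colors. The buffer visits one color at a time. Between visits it passes through a very long product region, which conducts poorly.

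We first build a completely shattered manifold following this pattern. We then reassemble it using high powers of Dehn twists, reversing the degeneration by twisting described in \cite{CS}. The colors become $2g-4$ lanes running out the single degenerate end, and each lane produces a harmonic function.

\section{Preliminaries}

Let $\Gamma$ be a singly degenerate surface group without parabolics, with limit set $\Lambda$ and domain of discontinuity $\Omega$. Its critical exponent is $2$ \cite{Can}. A finite measure $\mu$ on the sphere is \emph{conformal} if $\mu(\gamma A)=\int_A|\gamma'|^2\,d\mu$ for all $\gamma\in\Gamma$ and all Borel sets $A$. A \emph{Patterson--Sullivan measure} is a conformal probability measure supported on $\Lambda$. These measures form a compact convex set whose extreme points are the ergodic ones. Distinct ergodic ones are mutually singular.

The Poisson integral is a linear bijection from conformal measures to nonnegative harmonic functions on $N={\bf H}^3/\Gamma$ (see \cite{Su87}). If the function tends to $0$ at each point of $\Omega$, then the measure is supported on $\Lambda$. By the Krein--Milman theorem, $m$ linearly independent functions of this kind give at least $m$ ergodic Patterson--Sullivan measures.

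Since $\Omega\neq\emptyset$, the manifold $N$ has a Green's function $G(p,q)$. It is the increasing limit of the Dirichlet Green's functions of an exhaustion. For fixed $q$, it is bounded outside each neighborhood of $q$ and tends to $0$ as $p$ approaches $\Omega$.

The Bers slice of a Riemann surface $Y$ consists of the quasifuchsian groups with bottom conformal boundary $Y$. Its closure contains every geometrically finite surface group with bottom conformal boundary $Y$ \cite{Ab}. Such a group is a \emph{maximal cusp} if the curves of a pants decomposition are parabolic. The top boundary of its convex core is then a union of totally geodesic thrice-punctured spheres, which we also call pants. McMullen \cite{Mc} proved that maximal cusps are dense in the boundary of every Bers slice.

By a \emph{move} on a pants decomposition we mean the following operation. Take a curve $\alpha$ which borders two distinct pants, glue these along $\alpha$ to obtain a four-holed sphere $D$, and replace $\alpha$ by a curve $\beta\subset D$ meeting it twice. The associated \emph{block} is
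\[
B=D\times[0,1]-\bigl(\partial D\times[0,1]\ \cup\ \alpha\times\{0\}\ \cup\ \beta\times\{1\}\bigr).
\]
Agol \cite{Ag} observed that $B$ has a hyperbolic structure with totally geodesic boundary, made of two regular ideal octahedra. Its boundary consists of two lower and two upper pants. It has six cusps, each isometric to
\begin{equation}\label{cusp}
\bigl([0,w]\times({\bf R}/\ell{\bf Z})\times[1,\infty),\ \ y^{-2}(dx^2+d\theta^2+dy^2)\bigr)
\end{equation}
for constants $w$ and $\ell$. Thrice-punctured spheres are rigid, so blocks can be glued isometrically along pants in any pattern.

We will use the following version of Thurston's Dehn filling theorem. See Bonahon--Otal \cite{BO} and, for this generality, Futer--Purcell--Schleimer \cite{FPS}.

\begin{thm}\label{filling}
Let $V$ be a geometrically finite hyperbolic $3$-manifold, and let $\{s_k\}$ be distinct slopes on one of its rank two cusps. For large $k$, the Dehn filling of $V$ along $s_k$ has a geometrically finite structure $V_k$ with the same conformal boundary and rank one cusps as $V$. On each compact subset of $V$, the inclusions into $V_k$ are isotopic to embeddings which $C^\infty$-converge to an isometry.
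\end{thm}

\section{A colored path of pants decompositions}

From now on $g\ge3$ and $m=2g-4$. A \emph{state} consists of the following data:
\begin{enumerate}
\item a pants decomposition of $S$;
\item one of its curves $\delta$ which borders two distinct pants;
\item a coloring of the other $m$ pants by distinct colors $1,\dots,m$.
\end{enumerate}
The four-holed sphere $D$ obtained by gluing the two uncolored pants along $\delta$ is the \emph{buffer}.

Suppose that a curve $\gamma$ has the buffer on one side and a colored pair of pants $X$ on the other. If our next step is the $n$th, then a \emph{step across $\gamma$} has two parts.
\begin{enumerate}
\item[(i)] Perform $2^{n+1}$ moves inside $D$. We call this sequence the $n$th \emph{wall}.
\item[(ii)] Let $Z$ be the five-holed sphere obtained by gluing $D$ to $X$ along $\gamma$. Perform a move on $\gamma$, followed by further moves inside $Z$. In the resulting decomposition of $Z$, choose a pair of pants $X'$ which contains two boundary circles of $Z$. Give $X'$ the color of $X$, and let the rest of $Z$ be the new buffer $D'$.
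\end{enumerate}
We say that the step \emph{crosses} $\gamma$ and \emph{uses} the color of $X$.

The pants graph of $Z$ is connected, so we may prescribe which two of its five boundary circles lie on $X'$. There are finitely many such choices up to homeomorphism. We may therefore assume that the number of moves in (ii) is universally bounded. A curve which is removed by a move and later reappears is regarded as a new curve.

\begin{lem}\label{path}
There is a constant $b=b(g)$ such that any state begins an infinite sequence of steps with the following property. Every curve of every state, other than $\delta$, is crossed in one of the next $b$ steps. Moreover, every color is used in any $b$ consecutive steps.
\end{lem}

\begin{proof}
A curve $\beta\ne\delta$ survives until it is crossed. We first show that it can be crossed within $2g$ steps.

If exactly one side of $\beta$ lies on $D$, we may cross it at once. If both sides do, step across any available curve, placing one copy of $\beta$ on $X'$ and the other on $D'$. This returns us to the first case.

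If neither side lies on $D$, choose a shortest chain of adjacent colored pants $X_1,\dots,X_l$ such that $X_1$ is adjacent to $D$ and $X_l$ borders $\beta$. Step across a curve between $D$ and $X_1$. If $l>1$, place a circle of $X_1$ facing $X_2$ on $D'$, which shortens the chain. If $l=1$, place exactly one copy of $\beta$ on $D'$. We reach the first case after at most $m$ steps.

Now repeatedly cross an oldest curve other than $\delta$ in this way. There are $3g-4$ such curves at any time, so we may take $b=2g(3g-4)$. A colored pair of pants is unchanged until its color is used, and crossing one of its boundary curves uses its color. This proves the last claim.
\end{proof}

\section{The shattered manifold and its lanes}

Fix a maximal cusp $\rho_0$ in the boundary of the Bers slice of $Y$. Let $W$ be the part of its quotient manifold lying below the totally geodesic top pants. Choose a state on its pants decomposition and a sequence of steps as in Lemma \ref{path}. Attach one block to $W$ for each move, in order, and call the result $M$.

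Every curve is eventually removed. The cusps of the blocks which meet a given curve therefore close up to form a rank two cusp. Hence $M$ is a complete hyperbolic manifold. It is homeomorphic to $S\times{\bf R}$ minus a locally finite family of level curves, one for each curve in the path. It has a funnel with conformal boundary $Y$, which we cut off by a smooth closed strictly convex surface $F$.

Choose disjoint cusp neighborhoods whose closed horocycles in the $\theta$-direction have a common length $\ell$. The coordinate $y$ of \eqref{cusp} is then well defined in each cusp of $M$. Set $y=1$ outside the cusps, and call $y$ the \emph{height}. The \emph{thick part} of a block is the set where $y=1$.

The \emph{index} of a block is the number of the step in which it occurs. The index $n(c)$ of a cusp $c$ is the number of the step in which its curve is removed. We will only make estimates on blocks of large index. The letter $C$ denotes constants which are independent of all indices.

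We record three properties of $M$.
\begin{enumerate}
\item[(M1)] A cusp meeting a block of index $n$ has index between $n$ and $n+b$. There is a constant $b'$ such that points at distance at most $1$ lie in blocks whose indices differ by at most $b'$.
\item[(M2)] In each block, $\vol\{y\ge h\}\le Ch^{-2}$ and $\int_{\{y\le h\}}y^2\le C(1+\log h)$ for all $h\ge 1$. In each pair of pants, the set $\{y\ge h\}$ has area at most $C/h$.
\item[(M3)] The endpoints of a path of length at most $1$ in $\{y\le h\}$ are joined by a chain of at most $Ch$ adjacent blocks, all of which meet the path.
\end{enumerate}
The first statement of (M1) follows from Lemma \ref{path}. For the second, note that a set of small enough diameter lies either in one cusp or in two adjacent blocks. Property (M2) is a computation in \eqref{cusp}. Property (M3) holds because distinct pants of a block are at least $1/(Ch)$ apart within $\{y\le h\}$.

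Cut $M$ along the two pants in the middle of each wall. Let $Z_n$ be the union of the second half of the $n$th wall, the blocks from part (ii) of the $n$th step, and the first half of the next wall. It is connected. Apart from the four pants along which we cut, its boundary consists of the pants $X_n=X$ and $X_n'=X'$ of the $n$th step. If $n'$ is the next step to use the same color, then $X_n'=X_{n'}$.

The \emph{lane} $H_i$ is the chain obtained by gluing together the pieces $Z_n$ of color $i$ along these pants. Each lane has totally geodesic boundary, and the interiors of the lanes embed disjointly in $M$. The surface $X_n$ separates its lane into a \emph{past} and a \emph{future}. The future consists of the pieces $Z_{n'}$ of that color with $n'\ge n$.

We next construct a function of small energy which isolates the lanes from one another. Fix a smooth function $t:B\to[0,1]$ which is $0$ on the lower pants and $1$ on the upper pants, and which depends only on $x$ in each cusp. Then $|\nabla t|\le Cy$. On the $j$th block of the $n$th wall set
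\[
a=\bigl|1-2^{-n}(j-1+t)\bigr|,
\]
and set $a=1$ elsewhere. The function $a$ is continuous and vanishes in the middle of each wall.

In each cusp $c$, let $\zeta$ decrease from $1$ to $0$, linearly in $\log y$, between the heights $2^{n(c)}$ and $2^{n(c)+1}$. Set $\zeta=1$ below this range and outside the cusps, and $\zeta=0$ above it. Put $\psi=a\zeta$.

On each block of $Z_n$, properties (M1) and (M2) give
\[
\int\zeta^2|\nabla a|^2\le Cn4^{-n}\qquad\text{and}\qquad\int|\nabla\zeta|^2\le C4^{-n}.
\]
There are at most $C2^n$ blocks in $Z_n$, so
\begin{equation}\label{psi}
\int_{Z_n}|\nabla\psi|^2\le Cn2^{-n}.
\end{equation}

Finally, we localize to the future of $X_n$ in its lane $H_i$. Let $\sigma_n:H_i\to[0,1]$ be $0$ on the past of $X_n$ and $\min\{1,d_{H_i}(\cdot,X_n)\}$ on its future. Set $\chi_n=\sigma_n\psi$ on $H_i$ and $\chi_n=0$ elsewhere. This function is locally Lipschitz on $M$.

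Let $X_n^*$ be the part of $X_n$ of height at most $2^{n/2}$. Let $A_n$ be the image of $X_n^*\times[0,1]$ under the normal exponential map, taken toward the future.

\begin{lem}\label{collar}
The following hold for all large $n$.
\begin{enumerate}
\item The set $A_n$ lies in the lane of $X_n$. On $A_n$ we have $\psi\ge1/2$ and $|\nabla\chi_n|\le C$.
\item For every $f:A_n\to[0,1]$ of finite energy there is a constant $\bar f\in[0,1]$ such that
\[
\int_{A_n}(f-\bar f)^2\le C\int_{A_n}|\nabla f|^2.
\]
\item The support of $\nabla\sigma_n$ has volume at most $C$, and
\[
\int_{M-A_n}|\nabla\chi_n|^2\le C2^{-n/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
A normal segment of length at most $1$ issuing from $X_n^*$ has height at most $C2^{n/2}$. By (M1), it meets only blocks and cusps of index at least $n-b'$. Hence $\zeta=1$ and $|\nabla a|\le C2^{-n/2}$ along it. Since $a=1$ on $X_n$, we have $a\ge1/2$ along the segment when $n$ is large. The segment therefore cannot reach the middle of a wall, and (1) follows.

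For (2), the surfaces $X_n^*$ satisfy a Poincar\'e inequality with a uniform constant. Indeed, they are truncations of a fixed thrice-punctured sphere, and in each cusp one has the Hardy inequality
\[
\int_0^T\bigl(f(s)-f(0)\bigr)^2e^{-s}\,ds\le4\int_0^Tf'(s)^2e^{-s}\,ds .
\]
The exponential map pulls the metric back to $\cosh^2(r)\,g_{X_n}+dr^2$, which is uniformly comparable to the product metric. It therefore suffices to bound the multiplicity of this map.

The preimages of a point $p$ correspond to distinct lifts of $X_n$ within distance $1$ of a fixed lift of $p$. If $y(p)\le3$, their number is bounded by (M3) and the uniform local finiteness of the pants at bounded height. If $y(p)>3$, all the segments lie in one cusp $c$, which corresponds to a boundary curve of $X_n$. That curve is crossed at some step $n'\ge n$, so it borders the buffer throughout the $n'$th wall. The coordinate $x$ on $c$ thus ranges over a circle of length at least $2^n/C$. The surface $X_n$ meets this circle at most three times. Along each of our segments, $x$ changes by at most $C2^{n/2}$. For large $n$ there are therefore at most three preimages. This proves (2).

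A shortest path in the lane from a point to $X_n$ is a geodesic perpendicular to $X_n$. The support of $\nabla\sigma_n$ is thus covered by the exponential image of $X_n\times[0,1]$, which has bounded volume. The part of this image outside $A_n$ has volume at most $C2^{-n/2}$, by (M2). We have $|\nabla\sigma_n|\le1$, and $\sigma_n$ vanishes on $Z_{n'}$ for $n'<n$. Summing \eqref{psi} over $n'\ge n$ completes the proof of (3).
\end{proof}

\section{Reassembling the surface group}

Let $M^\dagger$ be obtained from $M$ by removing the funnel beyond $F$ and the part of each cusp $c$ above height $2^{n(c)+2}$. It contains the supports of the functions $\chi_n$. We now fill the cusps while changing the geometry of $M^\dagger$ very little.

\begin{prop}\label{reassemble}
There is a singly degenerate group $\rho$ without parabolics in the boundary of the Bers slice of $Y$, arbitrarily close to $\rho_0$, whose quotient manifold $N$ admits a $2$-bilipschitz embedding $M^\dagger\to N$. The complement of the image consists of the funnel of $N$ and a collection of solid tori.
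\end{prop}

\begin{proof}
List the blocks as $B_1,B_2,\dots$, and let $c_j$ be the cusp whose curve is removed by the $j$th move. We inductively construct manifolds $W_j$, starting with $W_0=W$. Each $W_j$ will be the part below the top pants of a maximal cusp $\rho_j$ with bottom conformal boundary $Y$. Set
\[
M_j=W_j\cup B_{j+1}\cup B_{j+2}\cup\cdots .
\]
We also construct submanifolds $M_j^\dagger\subset M_j$, starting with $M_0^\dagger=M^\dagger$. Each is the complement of a funnel and of neighborhoods of the remaining cusps.

Attach Fuchsian ends to the top pants of $W_j\cup B_{j+1}$. This gives a geometrically finite manifold $V$, homeomorphic to $S\times{\bf R}$ minus a level curve, with the single rank two cusp $c_{j+1}$. Let $s_k$ be the slope given by the meridian plus $k$ times the level longitude. Filling along $s_k$ amounts to regluing along a level surface by the $k$th power of a Dehn twist. The manifold $V_k$ of Theorem \ref{filling} is therefore homeomorphic to $S\times{\bf R}$. It is again a maximal cusp with bottom conformal boundary $Y$. For a large $k$, let $W_{j+1}$ be its part below the top pants.

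The set $M_j^\dagger\cap(W_j\cup B_{j+1})$ is compact. Theorem \ref{filling} gives an almost isometric embedding of a neighborhood of it into $V_k$. Above the top pants, $V$ and $V_k$ are canonically isometric, since thrice-punctured spheres are rigid. With suitable normalizations, the lifts to ${\bf H}^3$ of the embedding and of this isometry both converge to the identity as $k\to\infty$. We may thus interpolate between them in a thin collar above the pants, and extend by the identity on the later blocks.

The result is an embedding $M_j^\dagger\to M_{j+1}$ which is isometric outside a compact set. By taking $k$ large, we make it change the metric by less than any prescribed $\varepsilon_j$ in the $C^{j+2}$ norm. Let $M_{j+1}^\dagger$ be the union of its image with the filling solid torus.

Choose the $\varepsilon_j$ so small that the metrics converge smoothly on the union $N^\dagger$ of the $M_j^\dagger$. We also require that each inclusion $M_j^\dagger\to N^\dagger$ be $2$-bilipschitz and that $F$ remain strictly convex. The limit metric is hyperbolic. It is complete, because the solid tori are compact and each meets only finitely many blocks. Attach a funnel along $F$ to obtain a complete hyperbolic manifold $N$. The fillings are regluings along a locally finite family of level surfaces, so $N$ is homeomorphic to $S\times{\bf R}$.

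The holonomy $\rho$ of $N$ is the limit of the $\rho_j$, marked by the bottom surface. It therefore lies in the closure of the Bers slice. If the $\varepsilon_j$ are small enough, it is as close to $\rho_0$ as we wish.

The injectivity radius of $N$ is bounded below on the funnel, on the image of $W\cap M^\dagger$, and on the thick parts of the blocks. Every component of the rest of $N$ is relatively compact, so $N$ has no cusps. The pants contain essential loops of bounded length which exit the top end, so $N$ is not quasifuchsian. Hence $\rho$ is singly degenerate.
\end{proof}

\section{The harmonic functions}

Fix $N$ as in Proposition \ref{reassemble}, and regard $M^\dagger$ as a subset of $N$. Extend the functions $\chi_n$ by zero. From now on gradients and integrals are taken in the metric of $N$. This changes the estimates of Lemma \ref{collar} only by bounded factors.

Let $n_*$ be a large integer, to be chosen below. For each color $i$, Lemma \ref{path} provides steps $n_0^i<n_1^i<\cdots$ which use that color and satisfy
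\[
n_0^i\ge n_*,\qquad 2b'+2\le n_{k+1}^i-n_k^i\le2b'+2+b .
\]
We write $X_k^i$, $A_k^i$, $\sigma_k^i$ and $\chi_k^i$ for the objects associated to the step $n_k^i$, and drop the superscript when the color is fixed. By (M1) and our choice of spacing:
\begin{itemize}
\item the sequence $\sigma_k$ is nonincreasing, and the supports of the $\nabla\sigma_k$ are disjoint;
\item $\sigma_l=1$ on $A_k$ for $l<k$, and $\sigma_l=0$ on $A_k$ for $l>k$.
\end{itemize}

Choose a ball $U_k^i\subset A_k^i$ of fixed radius in the thick part of the block directly above $X_k^i$. Let $\nu_k^i$ be normalized volume measure on this ball.

Let $K=A_0^1\cup\dots\cup A_0^m$, a disjoint union. Exhaust $N$ by smooth compact domains containing $K$. On each domain, minimize the Dirichlet energy among functions which vanish on its boundary and equal $\delta_{ij}$ on $A_0^i$ for every $i$. The minimizers take values in $[0,1]$ and have bounded energy. A subsequence converges to a function $f_j:N\to[0,1]$ which equals $\delta_{ij}$ on $A_0^i$ and is harmonic on $N-K$.

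The key estimate is that $f_j$ retains its initial value along each lane, all the way out the end.

\begin{prop}\label{lanes}
If $n_*$ is large enough, then
\[
\Bigl|\int f_j\,d\nu_k^i-\delta_{ij}\Bigr|\le\frac1{2m}\qquad\text{for all $i$, $j$ and $k$.}
\]
\end{prop}

\begin{proof}
Fix $i$ and $j$. Write $f=f_j$ and $\epsilon=2^{-n_*/2}$, and set
\[
E_k=\int\chi_k^2\,|\nabla f|^2 .
\]
We will show that $E_k$ decays geometrically. All constants are independent of $k$ and $n_*$.

Let $\kappa\in[0,1]$, with $\kappa=\delta_{ij}$ if $k=0$. For $T\ge1$ put
\[
\eta=\chi_k\cdot\frac1T\sum_{l=k+1}^{k+T}(1-\sigma_l).
\]
This is a Lipschitz function with compact support. The function $\eta^2(f-\kappa)$ vanishes on $K$. For $k\ge1$ this is because $\eta$ does, and for $k=0$ it follows from our choice of $\kappa$. It is therefore an admissible variation of the minimizers, and $\int\nabla f\cdot\nabla(\eta^2(f-\kappa))=0$. The Cauchy--Schwarz inequality gives
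\[
\int\eta^2|\nabla f|^2\le4\int|\nabla\eta|^2(f-\kappa)^2 .
\]
The gradients $\nabla\sigma_l$ are bounded and have disjoint supports of bounded volume. Their total contribution to $\|\nabla\eta\|_{L^2}$ is thus at most $C/\sqrt T$. As $T\to\infty$, the functions $\eta$ converge pointwise to $\chi_k$. Using $|f-\kappa|\le1$, Fatou's lemma, and parts (1) and (3) of Lemma \ref{collar}, we obtain
\begin{equation}\label{cacc}
E_k\le4\int|\nabla\chi_k|^2(f-\kappa)^2\le C\int_{A_k}(f-\kappa)^2+C\epsilon\,2^{-k/2}.
\end{equation}
When $k=0$ the last integral vanishes. Hence $E_1\le E_0\le C\epsilon$.

When $k\ge1$, choose $\kappa$ using part (2) of Lemma \ref{collar}. The function $\chi_{k-1}^2-\chi_{k+1}^2$ is nonnegative everywhere and at least $1/4$ on $A_k$. So \eqref{cacc} gives
\[
E_{k+1}\le E_k\le C\int_{A_k}|\nabla f|^2+C\epsilon\,2^{-k/2}
\le C_1(E_{k-1}-E_{k+1})+C_1\epsilon\,2^{-k/2}
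\]
for some constant $C_1$. Rearranging,
\[
E_{k+1}\le\frac{C_1}{1+C_1}\,E_{k-1}+\epsilon\,2^{-k/2}.
\]
It follows that there is a constant $\tau<1$ such that
\begin{equation}\label{decay}
E_k\le C\epsilon\,\tau^k\qquad\text{for all }k .
\end{equation}

It remains to compare averages along the lane. Within a piece $Z_n$, one can pass from $X_n$ to $X_n'$ using only the blocks from part (ii) of the step and the last block of the $n$th wall. The balls $U_k$ and $U_{k+1}$ therefore lie in a connected union $R_k$ of the thick parts of boundedly many such blocks, all in the future of $X_k$. We have $\psi\ge1/2$ on $R_k$. The sets $R_k$ satisfy a uniform Poincar\'e inequality, so
\[
\Bigl|\int f\,d\nu_{k+1}-\int f\,d\nu_k\Bigr|^2\le C\int_{R_k}|\nabla f|^2 .
\]
For $k\ge1$ we have $\chi_{k-1}\ge1/2$ on $R_k$, and the last integral is at most $4E_{k-1}$. For $k=0$, a point of $R_0$ either has $\sigma_0=1$ or lies in $A_0$, where $f$ is constant. In this case the integral is at most $4E_0$.

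Since $\int f\,d\nu_0=\delta_{ij}$, summing over $k$ and applying \eqref{decay} gives
\[
\Bigl|\int f\,d\nu_k-\delta_{ij}\Bigr|\le C\sqrt\epsilon .
\]
This is at most $1/(2m)$ when $n_*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Maximal cusps are dense in the boundary of the Bers slice, and Proposition \ref{reassemble} produces groups arbitrarily close to any maximal cusp. It therefore suffices to find $m$ linearly independent nonnegative harmonic functions on $N$ which tend to $0$ at the conformal boundary.

Define
\[
u_k^i(p)=\int G(p,q)\,d\nu_k^i(q).
\]
This function is positive, and it is harmonic outside the closure of $U_k^i$. Fix a point $o$ in the interior of $M^\dagger$. The balls $U_k^i$ exit the degenerate end, so $u_k^i(o)$ is bounded as $k\to\infty$. By Harnack's inequality, a subsequence converges locally uniformly to a nonnegative harmonic function $u^i$ on $N$.

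The functions $u_k^i$ are uniformly bounded on $F$, and each tends to $0$ at infinity in the funnel. The maximum principle gives $u_k^i\le CG(\cdot,o)$ on the funnel. Hence $u^i$ tends to $0$ at the conformal boundary.

Choose a smooth compactly supported function $\omega$ which equals $1$ near $K$, and put $\phi_j=-\Delta((1-\omega)f_j)$. This function is smooth and compactly supported. Applying Green's formula on the exhausting domains and passing to the limit, we find that
\[
(1-\omega(q))f_j(q)=\int G(p,q)\,\phi_j(p)\,dp .
\]
For large $k$ the ball $U_k^i$ misses the support of $\omega$, so
\[
\int u_k^i\,\phi_j=\int f_j\,d\nu_k^i .
\]
Letting $k\to\infty$ and using Proposition \ref{lanes}, we see that each entry of the $m\times m$ matrix $\bigl(\int u^i\phi_j\bigr)$ is within $1/(2m)$ of the corresponding entry of the identity. This matrix is invertible, so $u^1,\dots,u^m$ are linearly independent.
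\end{proof}

\medskip\noindent
{\bf Remark.} We do not know whether $2g-4$ is optimal, or whether uniqueness holds in genus two. Our argument gives no upper bound. The number of pieces in a shattered surface suggests that a degenerate end should carry at most $2g-2$ ergodic measures.

\medskip\noindent
{\bf Historical Remarks.} Heins \cite{He} discovered that a single parabolic end of a Riemann surface of infinite genus can carry several independent positive harmonic functions. Theorem \ref{main} exhibits this behavior for a finitely generated Kleinian group. The construction of degenerate ends by repeated Dehn filling goes back to Thurston and to Bonahon--Otal \cite{BO}, and the octahedral manifold associated to a path of pants decompositions is due to Agol \cite{Ag}. The iteration leading to \eqref{decay} is Widman's hole-filling method \cite{Wi}.

\end{document}
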